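\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Low-energy decompositions with exponent $8/3$ for quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every $A\subseteq\F_p$ can be written as $S\sqcup T$ with
\[
\max\{\E(S),\E_f(T)\}\ll |A|^{8/3}\log (2|A|)+|A|^{7/2}p^{-1/2}
\]
for all non-degenerate quadratics $f$ not of the form $g(x)+cy$ or $cx+g(y)$. Here $\E$ is the additive energy and $\E_f$ counts solutions of $f(t_1,t_2)=f(t_3,t_4)$. For $f=x^2+y^2$ the bound is sharp when $|A|\ge p^{3/5}(\log p)^{6/5}$. For the excluded polynomials we obtain the exponent $11/4$ with two parts, and exponents tending to $8/3$ with more parts. This improves the exponent $14/5$ of Mohammadi and Stevens. The main tool is an asymptotic formula for the number of pairs of equal distances in a Cartesian product $X\times X\subseteq\F_p^2$.
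\end{abstract}
\maketitle

\section{Introduction}

Given a quadratic $f\in\F_p[x,y]$, we wish to split a set $A\subseteq\F_p$ into parts $S$ and $T$ for which
\[
\E(S):=|\{(s_1,\dots,s_4)\in S^4: s_1+s_2=s_3+s_4\}|
\]
and
\[
\E_f(T):=|\{(t_1,\dots,t_4)\in T^4: f(t_1,t_2)=f(t_3,t_4)\}|
\]
are both much smaller than $|A|^3$. For $|A|\le p^{3/5}$ and all but one family of admissible $f$, we save a factor $|A|^{1/3}$, up to a logarithm. Precise statements are in Section~\ref{sec:main}.

\subsection{Background}
If $f$ is a function of one linear form, then arithmetic progressions may admit no such splitting. This leads to the following condition.

\begin{definition}
A polynomial $f(x,y)$ is \emph{non-degenerate} if it cannot be written as $g(ax+by)$ with $g$ univariate. A non-degenerate quadratic is \emph{half-linear} if it has the form $g(x)+cy$ or $cx+g(y)$.
\end{definition}

Balog and Wooley \cite{BW} introduced the problem for $f=xy$, and showed that no exponent below $7/3$ is possible. For this $f$ and $|A|\le p^{5/8}$, Rudnev, Shkredov and Stevens \cite{RSS} found a decomposition with
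\begin{equation}\label{eq:old}
\max\{\E(S),\E_f(T)\}\lesssim|A|^{3-1/5}.
\end{equation}
Mohammadi and Stevens \cite[Theorem~1]{MS} extended \eqref{eq:old} to every non-degenerate quadratic, in the same range. Over the reals, with $f=xy$, the saving $1/5$ has been raised to $1/4$ in \cite{RSS}, to $7/26$ by Shakan \cite{Sha}, and to $3/11$ by Xue \cite{Xue}.

\subsection{Incidence theorems in prime fields}
The real results rest on the Szemer\'edi--Trotter theorem, which Lewko \cite{Lew} and Miao and Xie \cite{MX} recently proved over $\F_p$. Lewko deduced the sum-product exponent $52/41-\epsilon$ for $|A|\le p^{41/71}$, and $49/38-\epsilon$ for $|A|\le p^{1/3}$, the latter through Shakan's decomposition. Le Quang-Ham \cite{LQH} extended the incidence bound to algebraic families. Pham, Shen, Tran and Xue \cite{PSTX} proved an analogue of the theorem of Guth and Katz \cite{GK} on lines in three dimensions.

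We apply an estimate of Guth--Katz type to a set $X$ of large Fourier coefficients of $A$, and transfer the result to $A$ using Gauss sums. Shkredov \cite{Shk} used a transfer in the opposite direction to bound the multiplicative energy of the large spectrum. Our set $X$ is very large, and the transfer works only if the expected number of incidences appears with constant exactly $1$. Most of the paper is devoted to obtaining this constant.

\subsection*{Notation}
Throughout, $p$ is an odd prime, $\K$ is the algebraic closure of $\F_p$, and $e_p(x)=\exp(2\pi ix/p)$. Varieties are taken over $\K$, and \emph{rational} means defined over $\F_p$. The constants in $\ll$, $\gg$ and $O(\cdot)$ are absolute. The symbols $\lesssim$ and $\gtrsim$ also hide a fixed power of $\log(2|A|)$. The norms $\|\cdot\|_1,\|\cdot\|_2,\|\cdot\|_3$ refer to counting measure.

\section{Main results}\label{sec:main}

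Our main result has no restriction on the size of $A$, and one decomposition serves all the polynomials concerned.

\begin{theorem}\label{thm:main}
Every $A\subseteq\F_p$ with $|A|\ge2$ has a decomposition $A=S\sqcup T$ such that
\[
\max\{\E(S),\E_f(T)\}\ll|A|^{8/3}\log|A|+\frac{|A|^{7/2}}{p^{1/2}}
\]
for every non-degenerate quadratic $f\in\F_p[x,y]$ that is not half-linear.
\end{theorem}

The second term is necessary, by a variant of a construction of Garaev \cite{Gar}. Given $N\le p$, let $I$ be an interval of length $\lceil\sqrt{pN}\rceil$. By averaging, some translate of $I$ contains the squares of $N$ elements of $I$. Let $A$ consist of these elements and let $f=x^2+y^2$ or $f=x^2+y$. Then $A+A$ and $f(A,A)$ have size $O(\sqrt{pN})$. By the Cauchy--Schwarz inequality, every decomposition of $A$ has $\max\{\E(S),\E_f(T)\}\gg N^{7/2}p^{-1/2}$. Thus Theorem~\ref{thm:main} is sharp up to a constant for $|A|\ge p^{3/5}(\log p)^{6/5}$.

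For half-linear polynomials the exponent depends on the number of parts.

\begin{theorem}\label{thm:half}
Let $k\ge1$ and $\epsilon_k=1/(6-2^{2-k})$. Every $A\subseteq\F_p$ with $|A|\ge2$ has a decomposition $A=S\sqcup T_1\sqcup\dots\sqcup T_k$ such that, for every half-linear $f\in\F_p[x,y]$,
\[
\max\{\E(S),\E_f(T_1),\dots,\E_f(T_k)\}\ll|A|^{5/2+\epsilon_k}(\log|A|)^{3/2}+\frac{|A|^{7/2}}{p^{1/2}}.
\]
\end{theorem}

The exponent is $11/4$ for $k=1$, so \eqref{eq:old} is improved for every $f$ throughout its range. It is $27/10$ for $k=2$ and tends to $8/3$. We have not reached $8/3$ with two parts for half-linear $f$. For small sets, the gap between $8/3$ and the lower bound $7/3$ also remains.

Both theorems rely on the following formula.

\begin{theorem}\label{thm:dist}
Let $Q$ be a binary quadratic form over $\F_p$ with non-zero discriminant, and let $X\subseteq\F_p$ be non-empty. Then
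\[
|\{(u_1,\dots,u_4)\in(X\times X)^4: Q(u_1-u_2)=Q(u_3-u_4)\}|=\frac{|X|^8}{p}+O\Big(|X|^6\log\frac{2p}{|X|}\Big).
\]
\end{theorem}

For $|X|^4<p^2/6$ this follows quickly from \cite{Kol,PSTX}. The new content concerns larger $X$.

\subsection{Applications}
The first application is to expansion.

\begin{theorem}\label{thm:exp}
For every non-empty $A\subseteq\F_p$, every non-degenerate quadratic $f$, and either sign,
\[
\max\{|A\pm A|,|f(A,A)|\}\gtrsim\min\{|A|^{4/3},(p|A|)^{1/2}\}.
\]
\end{theorem}

For difference sets this improves the exponent $28/23$ of \cite[Theorem~4]{MS}; see Yao \cite{Yao} for recent work on sum sets. The second application is to characteristic zero.

\begin{theorem}\label{thm:zero}
Let $A\subset\mathbb C$ be finite with $|A|\ge2$, and fix a non-degenerate quadratic $f\in\mathbb C[x,y]$. Then Theorems~\ref{thm:main}, \ref{thm:half} and \ref{thm:exp} hold for $A$ and $f$, with the terms involving $p$ omitted.
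\end{theorem}

For real $A$ and $f=x^2+y^2$, the resulting exponent $4/3$ exceeds the exponent $49/38$ that Stevens and Warren \cite{SW} proved for general convex functions.

\section{Preliminaries}

\subsection{Incidence theorems}
The first lemma is \cite[Theorem~1.4]{PSTX}.

\begin{lemma}\label{lem:PSTX}
Take $n<p^2/6$ lines in $\F_p^3$, at most $s$ of them in any plane. For $k\ge3$, the number of points on at least $k$ of the lines is $O((n^{3/2}+ns)k^{-2}+nk^{-1})$.
\end{lemma}

Points on two lines are covered by Koll\'ar \cite[Corollary~40]{Kol}.

\begin{lemma}\label{lem:Kol}
Take $n<p^2/6$ rational lines in $\mathbb P^3$, at most $2\sqrt n$ in any plane and at most $4\sqrt n$ in any quadric. Then $O(n^{3/2})$ points lie on two or more of them.
\end{lemma}

We also need a special case of \cite[Theorem~1.1]{LQH}.

\begin{lemma}\label{lem:LQH}
Consider a bipartite graph whose vertex classes are subsets of $\F_p^2$ of size at most $n$, with adjacency given by the vanishing of a quadratic polynomial in the four coordinates. If the graph contains no $K_{3,3}$, then it has $O(n^{4/3}+n^2/p)$ edges.
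\end{lemma}

\subsection{Algebraic preliminaries}
We use B\'ezout's theorem in the following form \cite[Chapters~8 and~12]{Ful}. If three surfaces in $\mathbb P^3$ have finite intersection, then the local intersection numbers sum to the product of the degrees, and each is at least the product of the three multiplicities at the point.

\begin{lemma}\label{lem:SZ}
If $\Gamma\subseteq\mathbb A^4$ is irreducible of dimension $i$ and $X\subset\K$ is finite and non-empty, then $|\Gamma\cap X^4|\le|X|^i\deg\Gamma$.
\end{lemma}
\begin{proof}
If $i>0$, some coordinate is non-constant on $\Gamma$. Set it equal to each element of $X$ in turn, and use B\'ezout's inequality and induction.
\end{proof}

The next lemma is due to Chardin \cite{Cha}.

\begin{lemma}\label{lem:Cha}
The Hilbert function of an irreducible projective variety of dimension $r$ and degree $\delta$ is at most $\delta\binom{j+r}{r}$ in degree $j$.
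\end{lemma}

Finally, we need a consequence of the duality theorem of Scheja and Storch \cite{SS}.

\begin{lemma}\label{lem:SS}
Let $f_1,\dots,f_n$ be polynomials in $x=(x_1,\dots,x_n)$ over a field $F$. Write
\[
f_i(x)-f_i(x')=\sum_jg_{ij}(x,x')(x_j-x_j'),\qquad \det(g_{ij})=\sum_la_l(x)b_l(x').
\]
If the maximal ideal $\mathfrak m$ is an isolated zero of $f_1,\dots,f_n$, then the $a_l$ span $F[x]_{\mathfrak m}/(f_1,\dots,f_n)$ over $F$.
\end{lemma}

This is often stated for the whole algebra $F[x]/(f_1,\dots,f_n)$, assumed finite-dimensional. The local form follows by adjoining a variable $x_0$ and an equation $x_0g(x)=1$ that removes the other zeros. This multiplies the determinant by $g(x')$.

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:half}}

In this section we assume Theorem~\ref{thm:dist}. We first use it to construct weights that are well distributed with respect to squares and products. We then cover the additively structured part of $A$ by such weights, and finally bound the energies of the covered part.

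\subsection{Well-distributed weights}
For $w:\F_p\to\mathbb R$, define two seminorms by
\[
\|w\|_\square^4=\frac1p\sum_{t\ne0}\Big|\sum_xw(x)e_p(tx^2)\Big|^4,\qquad
\|w\|_\times^4=\frac1{p-1}\sum_{\chi\ne\chi_0}\Big|\sum_{x\ne0}w(x)\chi(x)\Big|^4,
\]
where $\chi$ runs over the non-trivial multiplicative characters. Let $\|w\|_*$ be their maximum. For $g:\F_p\to\mathbb C$, put $\check g(x)=p^{-1}\sum_\xi g(\xi)e_p(x\xi)$.

\begin{lemma}\label{lem:weight}
Let $X\subseteq\F_p$ have size $\mu p>0$, and suppose $|g|\le1_X$. Then there is $w\ge|\check g|^2$ with $\|w\|_1\ll\mu$ and $\|w\|_*^4\ll\mu^6\log(2/\mu)$.
\end{lemma}
\begin{proof}
Suppose first that $g=1_X$, and take $w=|\check g|^2$, so that $\|w\|_1=\mu$. Let $(Q,\kappa)$ be $(x^2+y^2,1/4)$ or $(xy,1)$. For $t\ne0$, the evaluation of Gauss sums gives
\[
\sum_{x,y}w(x)w(y)e_p(tQ(x,y))=\pm p^{-3}\sum_{u,u'\in X\times X}e_p(-\kappa Q(u-u')/t).
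\]
By orthogonality and Theorem~\ref{thm:dist}, whose main term is exactly the contribution of the zero frequency,
\begin{equation}\label{eq:dual}
\frac1p\sum_{t\ne0}\Big|\sum_{x,y}w(x)w(y)e_p(tQ(x,y))\Big|^2\ll\mu^6\log(2/\mu).
\end{equation}
For $Q=x^2+y^2$ the left side is $\|w\|_\square^4$. For $Q=xy$, put $R(\lambda)=\sum_{xy=\lambda}w(x)w(y)$. The left side of \eqref{eq:dual} is then $\min_c\sum_\lambda(R(\lambda)-c)^2$. This is at least $\min_c\sum_{\lambda\ne0}(R(\lambda)-c)^2=\|w\|_\times^4$.

In general, write $g=\sum_{j=0}^3i^jg_j$ with $0\le g_j\le1_X$. Let $g_{j,s}$ be the indicator function of $\{g_j>s\}$, so that $g_j=\int_0^1g_{j,s}\,ds$. By the Cauchy--Schwarz inequality,
\[
|\check g|^2\le w:=4\sum_{j=0}^3\int_0^1|\check g_{j,s}|^2\,ds.
\]
The bounds follow from the first case and the triangle inequality, since $\mu^6\log(2/\mu)$ is increasing on $(0,1]$.
\end{proof}

\subsection{Covering the additively structured part}
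Let $N\ge2$ and $1\le K\le N$, and put $L=\log(2N)$.

\begin{lemma}\label{lem:extract}
Suppose $U\subseteq\F_p$ satisfies $|U|\le N$ and $\E(U)>N^3/K$. Then there is a non-empty $V\subseteq U$ such that, for every $\alpha\in\F_p$, some $w\ge1_{V+\alpha}$ satisfies
\[
\|w\|_1\ll K|V|,\qquad\|w\|_*\ll|V|(K/N)^{1/2}L^{3/4}.
\]
\end{lemma}
\begin{proof}
Put $\hat U(\xi)=\sum_{u\in U}e_p(u\xi)$, so that $\E(U)=p^{-1}\sum_\xi|\hat U(\xi)|^4$. By Parseval's identity, frequencies with $|\hat U(\xi)|^2\le N^2/(2K)$ contribute at most $N^3/(2K)$. The others lie in the sets
\[
X_j=\{\xi:2^{-j-1}N<|\hat U(\xi)|\le2^{-j}N\},\qquad0\le j\ll L.
\]
Over this range, $\sum_j1/\min\{2^j,L\}\ll1$. Hence for some $j$ the numbers $\lambda=2^{-j}N$, $\mu=|X_j|/p$ and $\rho=\min\{2^j,L\}$ satisfy
\begin{equation}\label{eq:level}
\mu\lambda^4\gg\frac{N^3}{K\rho},\qquad\text{and so}\qquad\mu\gg\frac{2^{4j}}{KN\rho}\ge\frac{\rho}{KN}.
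\end{equation}
Let $g=\overline{\hat U}/|\hat U|$ on $X_j$ and $g=0$ elsewhere. Then $\sum_{u\in U}\check g(u)\ge\lambda\mu/2$.

List $U$ as $u_1,u_2,\dots$ in decreasing order of $|\check g|$. Choose $r$ to maximise $W=r|\check g(u_r)|^2$, and let $V=\{u_1,\dots,u_r\}$. Then $\lambda\mu/2\le\sum_{i\le N}(W/i)^{1/2}\le2(WN)^{1/2}$, so \eqref{eq:level} gives $W\gg\mu^{3/2}(N/(K\rho))^{1/2}$. Therefore
\[
1_V\le\frac{|V|}{W}|\check g|^2\ll|V|\Big(\frac{K\rho}{N}\Big)^{1/2}\mu^{-3/2}|\check g|^2.
\]
Translating $\check g$ by $\alpha$ does not change $|g|$, so we may apply Lemma~\ref{lem:weight} to the translate. The bound for $\|w\|_1$ follows from the lower bound for $\mu$ in \eqref{eq:level}. The bound for $\|w\|_*$ follows from $\rho\le L$ and $\log(2/\mu)\ll L$.
\end{proof}

We iterate this lemma in the manner of Balog and Wooley \cite{BW}.

\begin{proposition}\label{prop:cover}
Every $A\subseteq\F_p$ with $|A|\le N$ has a decomposition $A=S\sqcup T$ with the following properties. First, $\E(S)\le N^3/K$. Second, for every $\alpha\in\F_p$ some $w\ge1_{T+\alpha}$ satisfies $\|w\|_1\ll KN$ and $\|w\|_*^4\ll K^2N^2L^3$.
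\end{proposition}
\begin{proof}
Start with $S=A$. While $\E(S)>N^3/K$, move the set $V$ given by Lemma~\ref{lem:extract} from $S$ to $T$. The sizes of these sets sum to at most $N$, so the sum of their weights has the required properties.
\end{proof}

\subsection{Energy bounds}
Write $f=ax^2+bxy+cy^2+a'x+c'y+f_0$. Adding a constant to $f$ or interchanging its variables does not affect $\E_f$. Up to these operations, a non-degenerate quadratic is of one of four types:
\begin{enumerate}
\item[(I)] $f=a(x+\alpha)^2+c(y+\beta)^2$ with $ac\ne0$;
\item[(II)] $f=b(x+\alpha)(y+\beta)$ with $b\ne0$;
\item[(III)] $f=a(x+\alpha)^2+c'y$ with $ac'\ne0$, the half-linear case;
\item[(IV)] $ab\ne0$.
\end{enumerate}

\begin{proposition}\label{prop:energy}
The set $T$ of Proposition~\ref{prop:cover} satisfies
\[
\E_f(T)\ll\frac{KN^4}{p}+
\begin{cases}
K^2N^2L^3&\text{for types \textup{(I)} and \textup{(II)},}\\
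KNL^{3/2}\,\E(T)^{1/2}&\text{for type \textup{(III)},}\\
N^{8/3}&\text{for type \textup{(IV)}.}
\end{cases}
\]
\end{proposition}
\begin{proof}
Let $U=T+\alpha$, and let $w\ge1_U$ be given by Proposition~\ref{prop:cover}.

{\bf Type (I).} Let $E$ count solutions of $u_1^2+u_2^2=u_3^2+u_4^2$ in $U$. Replace the condition $u_4\in U$ by the weight $w(u_4)$ and expand in additive characters. Separating the trivial character and applying H\"older's inequality gives
\[
E\le N^3\|w\|_1/p+E^{3/4}\|w\|_\square.
\]
Thus $E\ll KN^4/p+K^2N^2L^3$. The same holds for $T+\beta$. By the Cauchy--Schwarz inequality, $\E_f(T)$ is at most the geometric mean of these two counts.

{\bf Type (II).} There are $O(N^2)$ solutions in which $f$ takes the value $0$. For the others, let $E$ count solutions of $u_1u_2=u_3u_4$ in $U\setminus\{0\}$. Multiplicative characters give $E\le N^3\|w\|_1/(p-1)+E^{3/4}\|w\|_\times$, and we conclude as before.

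{\bf Type (III).} We count solutions of $au_1^2+c't_1=au_2^2+c't_2$ with $u_i\in U$ and $t_i\in T$. Weighting $u_2$ by $w$ and using H\"older's inequality with exponents $2,4,4$ gives
\[
\E_f(T)\le N^3\|w\|_1/p+\E_f(T)^{1/2}\|w\|_\square\,\E(T)^{1/4}.
\]
This implies the stated bound.

{\bf Type (IV).} Here no property of $T$ is needed. Complete the square:
\[
f=a\Big(x+\frac{by+a'}{2a}\Big)^2+\gamma(y).
\]
The polynomial $\gamma$ has degree at most $2$, and is non-constant since $f$ is non-degenerate. Hence $f(x,y)=f(x',y')$ has $O(N^2)$ solutions in $T$ with $\gamma(y)=\gamma(y')$. Each other pair $(y,y')$ defines an irreducible conic in the $(x,x')$-plane. Since $b\ne0$, subtracting the equations for two distinct pairs gives the equation of a line. So two of the conics share at most two points, and Lemma~\ref{lem:LQH} applies with $n=N^2$.
\end{proof}

\subsection{Concluding the proofs}
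Let $N=|A|$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $K=\min\{N^{1/3}/L,(p/N)^{1/2}\}$. If $K<1$, take $S=A$. Otherwise apply Propositions~\ref{prop:cover} and~\ref{prop:energy}. Each of $N^3/K$, $K^2N^2L^3$ and $KN^4/p$ is at most $N^{8/3}L+N^{7/2}p^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Put $\kappa=N^{\epsilon_k}$ and $K_i=\min\{\kappa^{2-2^{1-i}},(p/N)^{1/2}\}$ for $0\le i\le k$. Then $K_0=1$, and for $i\ge1$ we have $1\le K_i\le N$ and $K_i\le\kappa K_{i-1}^{1/2}$. Starting with $S_0=A$, apply Proposition~\ref{prop:cover} with parameters $N$ and $K_i$ to write $S_{i-1}=S_i\sqcup T_i$. Since $\E(T_i)\le\E(S_{i-1})\le N^3/K_{i-1}$, Proposition~\ref{prop:energy} gives
\[
\E_f(T_i)\ll\kappa N^{5/2}L^{3/2}+N^{7/2}p^{-1/2}.
\]
By the choice of $\epsilon_k$, the set $S=S_k$ satisfies $\E(S)\le N^3/K_k=\max\{\kappa N^{5/2},N^{7/2}p^{-1/2}\}$.
\end{proof}

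\section{Proof of Theorem~\ref{thm:dist}}

As in \cite{GK}, the problem is one about intersecting lines in three dimensions. We first bound the number of points lying on many more lines than average. We then treat smaller fluctuations by a separate argument, which uses the Frobenius map.

\subsection{A family of lines}
Put $B=|X|$ and $n=B^4$. In coordinates that diagonalise $Q$,
\[
Q(x_1,x_2)-Q(x_3,x_4)=a(x_1-x_3)(x_1+x_3)-c(x_4-x_2)(x_4+x_2).
\]
So there is a linear isomorphism from $\F_p^4$ to the $2\times2$ matrices that takes this form to the determinant. Let $Y$ be the image of $X^4$. The quantity in Theorem~\ref{thm:dist} is
\[
\mathcal N=|\{(M,M')\in Y^2:\det(M-M')=0\}|.
\]
The Cauchy--Schwarz inequality, applied to the values of $Q(u_1-u_2)$, gives $\mathcal N\ge B^8/p$. It remains to prove the upper bound.

To a matrix $M$ with columns $y,z$ we attach the line
\[
\ell_M=\{(v_0:v_1:v_0y+v_1z)\}\subset\mathbb P^3.
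\]
Two such lines meet exactly when $\det(M-M')=0$. The matrices form a chart $\mathbb A^4$ of the Grassmannian, and their entries are, up to sign, affine Pl\"ucker coordinates. Lemma~\ref{lem:SZ} therefore gives the following property of $\cL=\{\ell_M:M\in Y\}$. For every irreducible subvariety $\Gamma$ of the Grassmannian,
\begin{equation}\label{eq:SZ}
|\cL\cap\Gamma|\le B^{\dim\Gamma}\deg\Gamma,
\end{equation}
where the degree refers to the Pl\"ucker embedding. In particular, at most $B^2$ lines of $\cL$ pass through a point or lie in a plane, at most $4B$ lie in an irreducible quadric, and at most $2B^3$ meet a given line.

Let $\cP=\mathbb P^3(\F_p)$. For $x\in\cP$, let $r(x)$ be the number of lines of $\cL$ through $x$. Every point with $r(x)>0$ has $x_0\ne0$ or $x_1\ne0$. Interchanging $y$ and $z$ interchanges these two charts, so it suffices to bound the number of rich points in the first. There the lines are $\{(t,y+tz)\}$.

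\subsection{A zero estimate}
Fix integers $1\le e\le d$. Let $R=\K[t,u_1,u_2,z_1,z_2]$, and let $R_j$ consist of the polynomials of degree at most $jd$ in $(t,u)$ and at most $je$ in $z$. The derivation
\[
D=\partial_t+z_1\partial_{u_1}+z_2\partial_{u_2}
\]
maps $R_j$ into $R_{j+1}$. It acts as $\partial_t$ after the substitution $u=y+tz$.

The next two lemmas follow the pattern of Nesterenko's multiplicity estimates \cite{Nes}, with a lower bound for Hilbert functions in the spirit of Chardin and Philippon \cite{CP}.

\begin{lemma}\label{lem:minprime}
Let $\fp\ne0$ be a minimal prime over an ideal generated by elements of $R_j$. If $D\fp\not\subseteq\fp$, then some $\phi\in\fp\cap R_{40j}$ has $D\phi\notin\fp$.
\end{lemma}
\begin{proof}
After replacing $(d,e)$ by $(jd,je)$, we may take $j=1$. Let $W$ be the variety of $\fp$, and let $r\le4$ be its dimension. Taking general linear combinations of the generators, we find $f_1,\dots,f_{5-r}\in R_1$ over which $\fp$ is minimal. We may assume that every $Df_i$ lies in $\fp$, since otherwise we are done.

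Embed $W$ in projective space by the monomials of $R_1$, and let $\delta$ be the degree of its closure. General $s_1,\dots,s_r\in R_1$ are algebraically independent on $W$, and $\K(W)$ has degree $\delta$ over $F=\K(s_1,\dots,s_r)\subseteq R_\fp$. Consider the ring homomorphism
\[
R_\fp/(f_1,\dots,f_{5-r})\longrightarrow\mathcal B:=\K(W)[\varepsilon]/(\varepsilon^2),\qquad\phi\longmapsto\phi+\varepsilon D\phi.
\]
It is onto because $D\fp\not\subseteq\fp$, and it makes $\mathcal B$ an $F$-algebra of dimension $2\delta$.

Identify $F$ with $\K(S_1,\dots,S_r)$ for indeterminates $S_i$. The source of the homomorphism is then the local algebra of the five polynomials $f_i$, $s_l-S_l\in F[t,u,z]$ at an isolated zero. By Lemma~\ref{lem:SS}, with divided differences as the $g_{ij}$, it is spanned over $F$ by $R_5$. Choose $2\delta$ elements of $R_5$ giving an $F$-basis of $\mathcal B$, and multiply them by the monomials of degree at most $35$ in the $s_l$. This shows that the image of $R_{40}$ in $\mathcal B$ has $\K$-dimension at least
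\[
2\delta\binom{35+r}{r}>\delta\binom{40+r}{r}.
\]
By Lemma~\ref{lem:Cha}, this image does not inject into $\K(W)$. A non-zero element of the kernel gives the required $\phi$.
\end{proof}

\begin{lemma}\label{lem:anyprime}
Let $P\in R_1$, and let $\fp$ be a prime containing $P$ but not every $D^jP$. Then some $\phi\in\fp\cap R_{41^5}$ has $D\phi\notin\fp$.
\end{lemma}
\begin{proof}
Suppose not. For $0\le i\le5$, consider the primes $\fp'\subseteq\fp$ that are minimal over $\fp\cap R_{41^i}$. Let $r_i\le4$ be the largest dimension of their varieties. Each $\fp'$ contains $P$ but not every $D^jP$, so $D\fp'\not\subseteq\fp'$. Lemma~\ref{lem:minprime} gives $\phi\in\fp'\cap R_{40\cdot41^i}$ with $D\phi\notin\fp'$. If $i\le4$, our supposition gives $D\phi\in\fp\cap R_{41^{i+1}}$. Hence every prime at stage $i+1$ strictly contains one at stage $i$, and $r_{i+1}<r_i$. This forces $r_5<0$, which is absurd.
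\end{proof}

\begin{proposition}\label{prop:zero}
Let $1\le e\le d<p$ and $0\ne P\in R_1$. The number of $(y,z)\in Y$ for which $P(t,y+tz,z)$ is the zero polynomial in $t$ is $O(d^2e^2+deB^2+eB^3)$.
\end{proposition}
\begin{proof}
Let $\mathcal Y\subset\mathbb A^4$ be the variety of all $(y,z)$ with this property. Let $\mathcal Z\subset\mathbb A^5$ be the common zero set of the $D^jP$, $j\ge0$. Since $d<p$, Taylor's formula shows that $\mathcal Z=\mathbb A^1\times\mathcal Y$ in the coordinates $(t,y,z)$.

Let $\mathcal W_1$ be the set of components of $\{P=0\}$. Given $\mathcal W_c$, choose $\phi_W$ by Lemma~\ref{lem:anyprime} for each $W\in\mathcal W_c$ not contained in $\mathcal Z$. Let $\mathcal W_{c+1}$ consist of the components of the sets $W\cap\{D\phi_W=0\}$. Members of $\mathcal W_c$ have codimension $c$. If a component of $\mathcal Z$ is strictly contained in $W$, then $W\not\subseteq\mathcal Z$, and both $\phi_W$ and $D\phi_W$ vanish on that component. Thus every component of $\mathcal Z$ belongs to some $\mathcal W_c$.

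Regard $\mathbb A^5$ as an open subset of the variety of incident point-line pairs in $\mathbb P^3$. Let $h$ and $H$ be the pull-backs of the hyperplane classes of $\mathbb P^3$ and of the Grassmannian. Both are globally generated, and $h^4=0$. Elements of $R_j$ extend to sections of $j\Lambda$, where $\Lambda=dh+eH$. By induction on $c$, for every monomial $\theta$ of degree $5-c$ in $h$ and $H$,
\begin{equation}\label{eq:class}
\sum_{W\in\mathcal W_c}\overline W\cdot\theta\ll\Lambda^c\cdot\theta.
\end{equation}

Let $\Gamma$ be a component of $\mathcal Y$ of dimension $i$, and let $W=\mathbb A^1\times\Gamma\in\mathcal W_{4-i}$. The classes $h,h^2,h^3$ push forward to the Grassmannian as its fundamental class, its hyperplane class, and the class of the plane of lines through a point. So $\deg\overline\Gamma=\overline W\cdot\theta_i$, where
\[
\theta_0=h,\qquad\theta_1=h^2,\qquad\theta_2=h^2H,\qquad\theta_3=2h^3H.
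\]
By \eqref{eq:class} and $h^4=0$, the components of dimension $0,1,2,3$ have total degree $O(d^2e^2)$, $O(de^2)$, $O(de)$, $O(e)$ respectively. Now apply \eqref{eq:SZ}, noting that $de^2B\le d^2e^2+deB^2$.
\end{proof}

\subsection{Rich points}
The interpolation in the next proof is taken from \cite{PSTX}, which builds on \cite{Lew}. One version of \cite{PSTX} contains an incidence bound for large families of lines that would also yield the proposition. Property \eqref{eq:SZ} allows a short direct proof.

\begin{proposition}\label{prop:rich}
There is an absolute constant $C_0\ge12$ such that, if $n\ge p^2/6$ and $k\ge C_0n/p^2$, then
\[
|\{x\in\cP:r(x)\ge k\}|\ll B^6/k^2.
\]
\end{proposition}
\begin{proof}
We have $k\ge2$ and may assume $k\le B^2$. Let $Z$ be the set of these points in the chart $x_0\ne0$, and put $m=|Z|$. Let $n(\Delta)$ be the number of lines of $\cL$ with at least $\Delta$ points of $Z$. Consider an integer $\Delta\le m$ with
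\[
\Delta>\Delta_0:=2+1600m/p^2+m^{1/2}/B,
\]
and put $\eta=20(m/\Delta^3)^{1/2}$. We construct a polynomial $P$ that vanishes, in the sense of Proposition~\ref{prop:zero}, on at least $n(\Delta)/2$ lines.

{\bf Case 1: $\eta\ge1$.} Take $e=\lceil\eta\rceil$ and $d=\Delta e-1$. At each $(t,u)\in Z$ we require $\tau^e$ to divide the polynomial $P(t+\tau,u+\tau z,z)$. The coefficient of $\tau^j$ has degree at most $e+j$ in $z$, so this imposes at most $4me\binom{e+2}{2}$ linear conditions in all. There are $\binom{d+3}{3}\binom{e+2}{2}$ unknowns, and $\binom{d+3}{3}>(\Delta e)^3/6>4me$. So a non-zero $P$ exists. On each line counted by $n(\Delta)$, the polynomial $P(t,y+tz,z)$ has at least $\Delta e>d$ roots with multiplicity, and hence is zero.

{\bf Case 2: $\eta<1$.} Take $e=1$ and $d=\lceil\eta\Delta/2\rceil-1$, and note that $\eta\Delta\ge20$. Keep each point of $Z$ independently with probability $\eta$. By the inequalities of Markov and Chebyshev, some sample has at most $8\eta m$ points, while at least $n(\Delta)/2$ lines each contain more than $d$ of them. Since $\binom{d+3}{3}>(\eta\Delta)^3/48>8\eta m$, some non-zero $P(t,u)$ of degree at most $d$ vanishes on the sample, and hence on these lines.

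In both cases $e\le d\le40(m/\Delta)^{1/2}<p\ll B^2$ and $e\le1+\eta$. Proposition~\ref{prop:zero} gives
\[
n(\Delta)\ll\frac{m^2}{\Delta^4}+\frac{mB^2}{\Delta^2}+\frac{m^{1/2}B^2}{\Delta^{1/2}}+\frac{m^{1/2}B^3}{\Delta^{3/2}}+B^3.
\]
A line of $\cL$ meets at most $2B^3$ others, so it has at most $\min\{p,4B^3/k\}$ points of $Z$. Summing over $\Delta$ up to this bound, and using $n(\Delta)\le n$ for $\Delta\le\Delta_0$, we get
\[
mk\le\sum_{\Delta\ge1}n(\Delta)\ll B^4+mn/p^2+m^{1/2}B^3+B^6/k.
\]
For large $C_0$ the second term can be absorbed into the left side. Since $B^4\le B^6/k$, the result follows.
\end{proof}

\subsection{Lines on surfaces with large multiplicities}
For a non-zero form $G\in\K[x_0,\dots,x_3]$, let $\nu_x(G)$ be its multiplicity at $x$, and define
\[
\tau(G)=(p+1)^2\deg G-\sum_{x\in\cP}\nu_x(G).
\]
Clearly $\tau(GG')=\tau(G)+\tau(G')$. The forms $P_{ij}=x_ix_j^p-x_i^px_j$ have common zero set $\cP$, which is finite. Hence two general linear combinations $P,P'$ of them meet $\{G=0\}$ in a finite set, and B\'ezout's theorem gives $\tau(G)\ge0$.

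The dichotomy that opens the next proof is that of St\"ohr and Voloch \cite{SV}. The derivation used in it was studied by Hirokado \cite{Hir}.

\begin{lemma}\label{lem:surface}
Let $G$ be an absolutely irreducible form of degree $c$ over $\F_p$ with $\tau(G)\le p^3/2$. Then the surface $\cS=\{G=0\}$ contains $O(c(c+p+B^2))$ lines of $\cL$.
\end{lemma}
\begin{proof}
Let $\partial=\sum_ix_i^p\,\partial/\partial x_i$. A rational line through $x$ also contains $x^{(p)}=(x_0^p:\dots:x_3^p)$, so $\partial G$ vanishes on every rational line in $\cS$. If $G$ does not divide $\partial G$, there are at most $c(c+p-1)$ such lines. We may therefore assume that $\partial G=UG$, where $U$ is zero or a form of degree $p-1$ over $\F_p$. Write $\nu_x=\nu_x(G)$, and for each rational line $\ell$ put
\[
d_\ell=c-\sum_{x\in\ell\cap\cP}\nu_x.
\]

{\bf Step 1: $p$ divides every $d_\ell$.} By Euler's identity,
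\[
\sum_i(x_i-x_i^p)\frac{\partial G}{\partial x_i}=(c-U)G.
\]
Expand about a non-zero $a\in\F_p^4$, putting $x=a+v$, so that $x_i-x_i^p=v_i-v_i^p$. Comparing terms of degree $\nu_a$ in $v$ gives $\nu_a=c-U(a)$ in $\F_p$. A form of degree $p-1$ takes the same value at all non-zero rational multiples of $a$, and sums to zero over any two-dimensional subspace of $\F_p^4$. Thus $\sum_{x\in\ell\cap\cP}\nu_x\equiv(p+1)c\equiv c\pmod p$.

{\bf Step 2: $\tau(G)\ll cp$.} Denote averages over all rational lines by a bar. Since $|\cP|=(p+1)(p^2+1)$,
\begin{equation}\label{eq:tau}
\sum_{x\in\cP}\nu_x=(c-\bar d)(p^2+1),\qquad\tau(G)=2cp+(p^2+1)\bar d.
\end{equation}
We may assume $\bar d>0$. The hypothesis then gives $\bar d\le p/2$ and $c\le p^2$.

Some partial derivative of $G$ is non-zero. B\'ezout's theorem for $G$, this derivative and a general $P$ gives $\sum_x\nu_x(\nu_x-1)\le c^2(p+1)$. Let $\psi$ be the function $x\mapsto\nu_x$ minus its mean on $\cP$. By \eqref{eq:tau},
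\[
\|\psi\|_2^2\le c^2(p+1)+c(p^2+1)-(c-\bar d)^2(p-1)\ll c^2+c\bar dp+cp^2\ll cp^2.
\]
Each point lies on $p^2+p+1$ rational lines, and two points lie on exactly one. Hence
\[
\sum_\ell(d_\ell-\bar d)^2=\sum_\ell\Big(\sum_{x\in\ell\cap\cP}\psi(x)\Big)^2=(p^2+p)\|\psi\|_2^2.
\]
There are more than $p^4$ rational lines, so $\overline{d^2}\le\bar d^{\,2}+O(c)$. By Step 1, $d_\ell^2\ge pd_\ell$ for every $\ell$. Therefore $p\bar d\le\bar d^{\,2}+O(c)\le p\bar d/2+O(c)$. Thus $\bar d\ll c/p$, and \eqref{eq:tau} gives the claim.

{\bf Step 3: counting the lines.} The forms $P_{ij}$ define a map $\pi$ that sends $x\notin\cP$ to the line through $x$ and $x^{(p)}$. If two distinct points have the same image, then that line is fixed by Frobenius. So $\pi$ is injective outside the finitely many rational lines, and the closure $\Sigma$ of $\pi(\cS\setminus\cP)$ is a surface in the Grassmannian. It contains every rational line in $\cS$, as the image of the non-rational points of that line.

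Since $G$ divides $\partial G$, the derivation $\partial$ acts on the fraction field of $\K[x_0,\dots,x_3]/(G)$. It kills every $P_{ij}$, and hence $\K(\Sigma)$. It does not kill $\K(\cS)$, because $\partial(x_j/x_i)=P_{ij}/x_i^2$. So $\K(\cS)/\K(\Sigma)$ is not separable, and has degree at least $p$.

Apply B\'ezout's theorem to $G$ and general $P,P'$. The points of $\cP$ contribute at least $\sum_x\nu_x$. The other points lie over a general linear section of $\Sigma$, and contribute $[\K(\cS):\K(\Sigma)]\deg\Sigma$. Thus $p\deg\Sigma\le\tau(G)$, and Step 2 gives $\deg\Sigma\ll c$. By \eqref{eq:SZ}, the surface $\cS$ contains $O(cB^2)$ lines of $\cL$.
\end{proof}

\subsection{Small fluctuations}
We now use the method of multiplicities \cite{DKSS}, letting the multiplicity depend on the point as in \cite{YZ}. For $\varphi:\cP\to\mathbb R$, write $\varphi(\ell)=\sum_{x\in\ell\cap\cP}\varphi(x)$.

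\begin{proposition}\label{prop:bias}
Let $\varphi:\cP\to\mathbb R$ have sum zero, and let $\Delta>0$. Then
\[
|\{\ell\in\cL:\varphi(\ell)\ge\Delta\}|\ll\sigma^2+\sigma B^2,\qquad\text{where}\quad\sigma=p+\frac{\|\varphi\|_2^2}{\Delta^2}+p\Big(\frac{\|\varphi\|_3}{\Delta}\Big)^{3/2}.
\]
\end{proposition}
\begin{proof}
Rescale so that $\Delta=34(p+1)$. Let $b$ be the least positive integer with $b\ge\|\varphi\|_2^2/|\cP|$ and $b^2\ge\|\varphi\|_3^3/|\cP|$. Put $s=(p+1)(b+4)$, so that $s\ll\sigma$. If $b>p$, the trivial bound $p^4$ suffices, so assume $b\le p$.

We seek a form of degree $s$ with multiplicity at least $\mu_x=\max\{0,\lceil b+\varphi(x)\rceil\}$ at every $x\in\cP$. With $a=b+2$, the number of conditions at $x$ satisfies
\[
6\binom{\mu_x+2}{3}\le\max\{0,a+\varphi(x)\}^3\le a^3+3a^2\varphi(x)+3a\varphi(x)^2+|\varphi(x)|^3.
\]
The linear term sums to zero. The total number of conditions is therefore at most $|\cP|(a^3+4a^2)/6\le s^3/6<\binom{s+3}{3}$, and a non-zero such form $F$ exists over $\F_p$. Since $\sum_x\nu_x(F)\ge b|\cP|$,
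\begin{equation}\label{eq:tauF}
\tau(F)\le4(p+1)^3+2bp(p+1)\le6(p+1)^3\le15p^3.
\end{equation}

Let $\ell\in\cL$ satisfy $\varphi(\ell)\ge\Delta$. For a Hasse derivative of $F$ of order $j<30$, the multiplicities at the rational points of $\ell$ sum to at least $(p+1)(b+34-j)>s$. Such a derivative must vanish on $\ell$. Hence $F$ has multiplicity at least $30$ at every $\K$-point of $\ell$.

Factor $F=\prod_iG_i^{a_i}$ over $\K$, and let $F_0=\prod_iG_i$. A general linear combination of the partial derivatives of $F_0$ is coprime to $F_0$, so at most $s^2$ lines lie in the singular locus of $F_0$. Suppose $\ell$ is not one of them. Then $\ell$ lies on exactly one surface $\{G_i=0\}$, and evaluating the multiplicity of $F$ at a smooth point of $F_0$ on $\ell$ gives $a_i\ge30$. Frobenius fixes $\ell$ and permutes the components, so $G_i$ can be taken over $\F_p$. Since $\tau$ is additive and non-negative, \eqref{eq:tauF} gives $\tau(G_i)\le p^3/2$. Summing the bound of Lemma~\ref{lem:surface} over these components gives $O(s^2+sB^2)$ lines.
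\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:dist}}
Two distinct rational lines that meet do so in one point of $\cP$. Hence
\[
\mathcal N=n+\sum_{x\in\cP}r(x)(r(x)-1).
\]

{\bf Case 1: $n<p^2/6$.} Recall that $r(x)\le B^2$. By Lemmas~\ref{lem:PSTX} and~\ref{lem:Kol}, there are $O(B^6/k^2)$ points with $r(x)\ge k$, for each $2\le k\le B^2$. Dyadic summation gives $\mathcal N\ll B^6\log(2B)\le B^6\log(2p/B)$.

{\bf Case 2: $n\ge p^2/6$.} Put $k_0=C_0n/p^2$. Summing Proposition~\ref{prop:rich} over dyadic $k$ between $k_0$ and $B^2$ gives
\begin{equation}\label{eq:top}
\sum_{r(x)>k_0}r(x)^2\ll B^6\log(2p/B).
\end{equation}
Let $r'=\min\{r,k_0\}$, let $\varphi$ be $r'$ minus its mean on $\cP$, and put $V=\|\varphi\|_2^2$. We claim that $V\ll B^6$, and may suppose that $V\ge B^6$. Since $\varphi\ge0$ wherever $r\ne r'$,
\[
V=\sum_x\varphi(x)r'(x)\le\sum_x\varphi(x)r(x)=\sum_{\ell\in\cL}\varphi(\ell).
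\]
Apply Proposition~\ref{prop:bias} with $\Delta=vV^{1/2}/B$ for $v\ge1$. As $|\varphi|\le k_0$, we have $p^2\|\varphi\|_3^3\ll B^4V$, and so
\[
\sigma\ll p+B^2v^{-2}+B^{7/2}V^{-1/4}v^{-3/2}\ll p+B^2v^{-3/2}\ll B^2.
\]
Thus $O(pB^2+B^4v^{-3/2})$ lines of $\cL$ have $\varphi(\ell)\ge\Delta$. For $v<1$ we use the trivial bound $B^4$. Integrating over $0\le\Delta\le(p+1)k_0$ yields
\[
V\ll B^3V^{1/2}+p^2k_0B^2\ll B^3V^{1/2}+B^6,
\]
which proves the claim.

The mean of $r$ on $\cP$ is $\bar r=n/(p^2+1)$. The claim and \eqref{eq:top} give
\[
\|r-\bar r\|_2^2\le2V+2\|r-r'\|_2^2\ll B^6\log(2p/B).
\]
Finally,
\[
\mathcal N\le\sum_xr(x)^2=\frac{(p+1)n^2}{p^2+1}+\|r-\bar r\|_2^2\le\frac{B^8}{p}+\frac{B^8}{p^2}+O\Big(B^6\log\frac{2p}{B}\Big).
\]
Since $B\le p$, this completes the proof.\qed

\section{Proofs of Theorems~\ref{thm:exp} and \ref{thm:zero}}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
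We may assume that $N=|A|$ is large. If $f$ is not half-linear, apply Theorem~\ref{thm:main}. Otherwise apply Theorem~\ref{thm:half} with $k=\lceil\log_2\log N\rceil$. Then $N^{\epsilon_k}\ll N^{1/6}$, because $\epsilon_k-1/6\ll2^{-k}$. In either case some part has size $\gtrsim N$. We conclude by applying to that part the appropriate one of the inequalities $|S\pm S|\,\E(S)\ge|S|^4$ and $|f(T,T)|\,\E_f(T)\ge|T|^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $\mathcal R$ be the ring generated by $A$ and the coefficients of $f$. By a theorem of Vu, Wood and Wood \cite[Theorem~1.1]{VWW}, given finitely many non-zero elements of $\mathcal R$, there are infinitely many $p$ with a homomorphism $\mathcal R\to\F_p$ that kills none of them. Apply this to the non-zero elements of $A-A$ and to the non-zero members of the list
\[
a,\quad b,\quad c,\quad a',\quad c',\quad b^2-4ac,\quad 2ac'-ba',\quad 2ca'-bc',
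\]
and choose $p\ge|A|^2$. The homomorphism is injective on $A$, and takes $f$ to a non-degenerate quadratic of the same type. Decompose the image of $A$ by Theorem~\ref{thm:main} or~\ref{thm:half}; by the choice of $p$, the first term of the bound dominates. Solutions in $A$ map injectively to solutions in the image, so the corresponding decomposition of $A$ satisfies the same bound. The expansion estimate follows as above.
\end{proof}

\end{document}
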